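\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Tubes with constant nonlocal mean curvature]{Wandering and knotted tubes with constant nonlocal mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Meeks and of Korevaar, Kusner and Solomon, a properly embedded annulus in $\R^3$ with nonzero constant mean curvature is a Delaunay surface. We show that this classification fails for the nonlocal mean curvature, for every order $\alpha\in(0,1)$ and in every dimension $N\ge3$. We construct a connected, properly embedded tube with constant nonlocal mean curvature which is locally close to a Delaunay hypersurface and whose rescalings follow every path in $\R^N$. We also find surfaces of finite topology in $\R^3$ with constant nonlocal mean curvature having a knotted torus as a component. The proofs use a gluing theorem in which tubes are bent by their mutual attraction.
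\end{abstract}

\maketitle

\section{Introduction and main results}

Fix $\alpha\in(0,1)$ and $N\ge3$, and put $K(z)=|z|^{-N-\alpha}$. If $E\subset\R^N$ is open and its boundary is of class $C^{1,\beta}$ with $\beta>\alpha$, the nonlocal mean curvature (NMC) of $\partial E$ is
\begin{equation}\label{vol}
H_E(x)=PV\int_{\R^N}\bigl(1_{E^c}(y)-1_E(y)\bigr)K(x-y)\,dy,\qquad x\in\partial E.
\end{equation}
For the sets to which we apply it, the divergence theorem gives the equivalent formula
\begin{equation}\label{surf}
H_E(x)=-\frac2\alpha\int_{\partial E}(x-y)\cdot\nu(y)\,K(x-y)\,dy,
\end{equation}
where $\nu$ is the outer unit normal. This curvature goes back to \cite{CS,CRS}. It is constant on critical points of the fractional perimeter with prescribed volume, and we then speak of CNMC hypersurfaces.

Three results describe the simplest embedded surfaces of nonzero constant mean curvature in $\R^3$. Alexandrov proved that the compact ones are spheres. Delaunay found the periodic surfaces of revolution. Finally, Meeks \cite{M} proved that every properly embedded annular end stays at bounded distance from a ray, and Korevaar, Kusner and Solomon \cite{KKS} proved that it converges to a Delaunay surface and that every properly embedded annulus is a Delaunay surface.

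The first two results have nonlocal counterparts. Bounded CNMC sets are balls, by Cabr\'e, Fall, Sol\`a-Morales and Weth \cite{CFSW} and by Ciraolo, Figalli, Maggi and Novaga \cite{CFMN}. Nonlocal Delaunay hypersurfaces were constructed by Cabr\'e, Fall and Weth \cite{CFW}. The aim of this paper is to show that the third result has no nonlocal counterpart, for any $\alpha$.

We recall \cite[Theorem 1.1 and Proposition 3.4]{CFW}. Fix $\beta$ with $\alpha<\beta<\min\{1,2\alpha+1/2\}$. There are $\mu,H_0>0$ and smooth maps $a\mapsto\ell(a)>0$ and $a\mapsto U_a\in C^{1,\beta}(\R/\Z)$, defined for small $|a|$, such that $U_a$ is even,
$$
\ell(0)=2\pi,\qquad U_a(t)=\mu+a\cos2\pi t+O(a^2),
$$
and the hypersurface
$$
D_a(t,\theta)=\bigl(\ell(a)t,\,U_a(t)\theta\bigr),\qquad (t,\theta)\in\R\times S^{N-2},
$$
has NMC equal to $H_0$. We call $a$ its amplitude. Our main result is the following.

\begin{theorem}\label{main}
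Let $N\ge3$ and $\alpha\in(0,1)$, and let $a_0>0$ be sufficiently small. Let $\eps>0$, and let $\Theta$ be any function with $\Theta(r)\to\infty$ as $r\to\infty$. Then there is a proper embedding $X:\R\times S^{N-2}\to\R^N$, whose image is the smooth boundary of a connected open set $E$, with the following properties.
\begin{itemize}
\item[(i)] $H_E\equiv H_0$ on $\partial E$.
\item[(ii)] On each set $[j-2,j+2]\times S^{N-2}$, $j\in\Z$, the map $X$ is $\eps$-close in $C^{1,\beta}$ to the composition of $D_{a_0}$ with an isometry of $\R^N$.
\item[(iii)] For every continuous path $\gamma:[0,1]\to\R^N$ and every $\delta>0$ there are $R>1/\delta$ and a continuous increasing function $t:[0,1]\to\R$ such that
$$
|R^{-1}X(t(s),\theta)-\gamma(s)|<\delta\qquad\text{for all }s\in[0,1],\ \theta\in S^{N-2}.
$$
In particular, $\partial E$ lies in no half-space, and hence in no solid cylinder.
\item[(iv)] $|\partial E\cap B_r|\le r\,\Theta(r)$ for all large $r$.
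\end{itemize}
\end{theorem}

Classical annular ends have linear area growth. By (iii) our hypersurface does not, while by (iv) its growth can be as close to linear as one wishes.

Our second theorem concerns compact components. In the classical theory each of them is a sphere. Recall that a knot type is \emph{strongly invertible} if it has a smooth representative which is mapped to itself, with reversed orientation, by a rotation of angle $\pi$. The unknot and all torus knots are examples.

\begin{theorem}\label{knots}
Let $N=3$ and $\alpha\in(0,1)$. For every strongly invertible knot type there is an open set $E\subset\R^3$ with smooth boundary and $H_E\equiv H_0$ which has finitely many components. One of them is a solid torus of the given knot type, and each of the others is bounded by an annulus with two Delaunay ends.
\end{theorem}

Delaunay ends are defined in Section~\ref{s:op}. We do not know whether the symmetry assumption on the knot can be removed. We construct all hypersurfaces in the class $C^{1,\beta}$. They are then $C^\infty$ by the regularity theory of \cite[Section 3.3]{BFV} and \cite[Theorem 1.5]{F2}.

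Other unbounded hypersurfaces with nonzero constant NMC have been found by bifurcation or by minimization. These include periodic bands in the plane \cite{CFSW}, lattices of near-spheres \cite{CFW2}, multiply periodic slabs \cite{MNT}, and minimizers of the periodic fractional perimeter \cite{DDDV,CCM}. See also the survey \cite{F1} and the recent papers \cite{AB,B}. All these examples are periodic. We know of no earlier example of a bent CNMC tube, or of a compact component which is not a topological sphere.

In the classical setting, Kapouleas \cite{K} constructed surfaces modelled on graphs, and Mazzeo and Pacard \cite{MP} developed the analysis of Delaunay ends. Our gluing theorem is a nonlocal version of the end-to-end construction of Ratzkin \cite{R} and of Jleli and Pacard \cite{JP}, and our flux is the analogue of the force in \cite{KKS}. Gluing with Delaunay-type ends was carried out for the fractional Yamabe equation in \cite{ADGW}.

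We now describe the proof. Two perpendicular tubes at a large distance attract each other, and in equilibrium each of them is bent by a small angle. This configuration, which we call a crossing, has no classical analogue. Placing a crossing at each vertex of a large polygon, we join two tubes of a CNMC hypersurface into one, at the price of creating new tubes. The new tubes are put at the end of a queue, and the operation is repeated. In the limit a single tube remains.

The main difficulty is that interactions decay only polynomially, while Jacobi fields grow linearly. We therefore measure deformations in a Lipschitz norm, and errors by their total force on arbitrary segments of the tubes. A flux formula shows that the NMC is smooth between these spaces, with bounds independent of the lengths of the tubes. It is then enough to know that errors tend to zero, at any rate.

Section~\ref{s:op} introduces this setting, and Section~\ref{s:lin} treats the linearized operator at a Delaunay hypersurface. Section~\ref{s:glue} contains the crossings and the gluing theorem. We prove Theorem~\ref{main} in Section~\ref{s:proof}, the regularity of the NMC operator in Section~\ref{s:reg}, and Theorem~\ref{knots} in Section~\ref{s:knots}.

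\section{The NMC operator acting on systems of tubes}\label{s:op}

\subsection{Systems of tubes}
We fix $a_0>0$ so small that Proposition~\ref{delaunay} below holds for $0<a\le2a_0$.

A \emph{tube} is the boundary of a solid tube, parametrized by a $C^{1,\beta}$ map $X(t,\theta)$ on $\R\times S^{N-2}$. Either $X$ is a proper embedding, or the tube is closed: $X(t+n,\theta)=X(t,O\theta)$ for some integer $n>0$ and some $O\in O(N-1)$, and $X$ embeds the quotient. We allow the changes of parameters $t\mapsto\pm t+j$, $j\in\Z$, and $\theta\mapsto O\theta$. The \emph{deviation} of the tube is
$$
\sup_{j\in\Z}\ \inf_{Q\in O(N)}\|\nabla X-Q\nabla D_{a_0}\|_{C^{0,\beta}(\{|t-j|\le2\})}.
$$
An end $t\to+\infty$ is a \emph{Delaunay end}, with amplitude $a$ and direction $u=Qe_1$, if $\nabla X-Q\nabla D_a\to0$ in these local norms.

A \emph{system} $\Sigma$ is a finite union of tubes bounding disjoint closed solid tubes, whose ends are Delaunay ends with distinct directions. We require that the deviation be less than a small number $\delta_0$. A \emph{cell} is a set $Z=X([j,j+1]\times S^{N-2})$, and a \emph{segment} is a finite union of consecutive cells. Let $\eta_Z=\sin^2\pi t$ on $Z$ and $\eta_Z=0$ elsewhere. Since $a_0\ne0$, we can fix $\delta_0$ so that all amplitudes lie in $(a_0/2,2a_0)$ and
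\begin{equation}\label{gram}
\text{the matrices }\int\eta_Z\,\nu\otimes\nu\text{ are uniformly positive definite.}
\end{equation}

Every system has the following properties for some constant $M$.
\begin{itemize}
\item[(G1)] In each ball of radius $1/M$ centred on $\Sigma$, the system is a graph with $C^{1,\beta}$ norm at most $M$.
\item[(G2)] For all $r\ge1$, all $x$ and all segments $A$,
$$
|\Sigma\cap B_r(x)|\le Mr,\qquad \bigl|\{(y,y')\in A\times(\Sigma\setminus A):|y-y'|\le r\}\bigr|\le Mr^2.
$$
\item[(G3)] Each end contains a half-tube $\{t\ge0\}$ on which $|X(t,\theta)-X(t',\theta')|\ge|t-t'|/M$ and $X(t,\theta)$ is at distance at least $t/M$ from the rest of $\Sigma$.
\end{itemize}

\subsection{A flux formula}
For $x,y\in\Sigma$ write $z=x-y$, $\nu=\nu(x)$, $\nu'=\nu(y)$, and
$$
\Phi(x,y)=-\frac2\alpha K(z)\bigl\{(z\cdot\nu')\nu+(z\cdot\nu)\nu'-(\nu\cdot\nu')z\bigr\}=-\Phi(y,x).
$$

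\begin{lemma}\label{flux}
For every segment $A$ of a system $\Sigma$ with NMC $H$,
\begin{equation}\label{gA}
g_A:=\int_A(H-H_0)\nu=\iint_{A\times(\Sigma\setminus A)}\Phi-H_0\int_A\nu .
\end{equation}
\end{lemma}

\begin{proof}
Multiply $K$ by a radial cutoff vanishing near $0$ and near infinity. Then $zK(z)$ is the gradient of a compactly supported function. By the divergence theorem, the integral in $y$ of $(z_i\nu'_j-z_j\nu'_i)K$ over each tube vanishes. Thus the last two terms of $\Phi$ cancel after integration in $y$, and the first gives $H(x)\nu(x)$ by \eqref{surf}. The integral of $\Phi$ over $A\times A$ is zero by antisymmetry. We can remove the cutoff because $|z|^{1-N-\alpha}$ is integrable on $A\times(\Sigma\setminus A)$.
\end{proof}

By Stokes' theorem, $\int_{\{j\le t\le k\}}\nu=V_k-V_j$, where $V_j$ is, up to sign, the vector area spanned by the section $t=j$. We call this section \emph{$\rho$-isolated} if $\nabla X$ is $2\delta_0$-close to a fixed $Q\nabla D_{a_0}$ on $\{|t-j|\le\rho\}$, and the rest of $\Sigma$ is at distance at least $\rho$ from the section. Its \emph{flux} is then
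$$
T_j=\iint_{j-\rho<t(x)<j<t(y)<j+\rho}\Phi-H_0V_j .
$$
Increasing $\rho$ changes $T_j$ by $O(\rho^{-\alpha})$. If all sections from $j$ to $k$ are $\rho$-isolated, then
\begin{equation}\label{cons}
g_{\{j\le t\le k\}}=T_k-T_j+O(\rho^{-\alpha}).
\end{equation}
Indeed, the two sides agree when only pairs with $|x-y|\le\rho/2$ are kept, and the remaining pairs are estimated by (G2).

On $D_a$ we can take $\rho=\infty$. The flux is then independent of $j$, and by symmetry it equals $\tau(a)e_1$ for a number $\tau(a)$. To an end of amplitude $a$ and direction $u$ we associate the \emph{force} and the \emph{period}
$$
b=\tau(a)u,\qquad P=\ell(a)u .
$$

\subsection{The functional setting}
Let $\cX$ be the space of vector fields $\xi:\Sigma\to\R^N$, modulo constants, with
\begin{equation}\label{norm}
\|\xi\|=\sup_{x\ne y}\frac{|\xi(x)-\xi(y)|}{|x-y|}+\|\nabla\xi\|_{C^{0,\beta}(\Sigma)}<\infty
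\end{equation}
and such that, on each end, $\nabla(\xi\circ X-\dot D)\to0$ for some field
\begin{equation}\label{geom}
\dot D=BQD_a+\dot a\,Q\partial_aD_a,\qquad B^T=-B,\quad\dot a\in\R .
\end{equation}
Here $B$ and $\dot a$ are bounded linear functions of $\xi$. They determine $\dot u=Bu$, $\dot b$ and $\dot P$. We deform $\Sigma$ by
$$
Y_\xi=\mathrm{id}+\xi+\sum_{\rm ends}\chi(t)\bigl(e^BQD_{a+\dot a}-QD_a-\dot D\bigr),
$$
where $\chi=0$ for $t\le1$ and $\chi=1$ for $t\ge2$. The sum is $O(\|\xi\|^2)$ in the norm \eqref{norm}. For small $\xi$, the image $Y_\xi(\Sigma)$ is a system whose ends have amplitudes $a+\dot a$ and directions $e^Bu$.

Let $\cY$ be the closure of the compactly supported pairs $(f,g)$, where $f$ is a function on $\Sigma$ and $g=(g_Z)$ is a family of vectors indexed by the cells, in the norm
$$
\|f\|_{C^{0,\beta-\alpha}(\Sigma)}+\sup_{A\text{ segment}}\Bigl|\sum_{Z\subset A}g_Z\Bigr| .
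$$
Let $h(\xi)=H\circ Y_\xi-H_0$, where $H$ is the NMC of $Y_\xi(\Sigma)$. Let $g_A(\xi)$ and $T_j(\xi)$ be the quantities above for $Y_\xi(\Sigma)$. For $\lambda=(\lambda_Z)$ in the space $c_0$ of families of vectors tending to zero, put
$$
\cF(\xi,\lambda)=\Bigl(h(\xi)-\sum_Z\eta_Z\,\lambda_Z\cdot\nu,\ \bigl(g_Z(\xi)\bigr)_Z\Bigr),\qquad L=D\cF(0).
$$
The next result is proved in Section~\ref{s:reg}.

\begin{proposition}\label{smooth}
There are $r,C>0$, depending on $\Sigma$ only through $M$, such that the following holds in the ball of radius $r$ of $\cX\times c_0$.
\begin{itemize}
\item[(i)] $\cF$ is a smooth map into $\cY$, and $\|D\cF\|+\|D^2\cF\|\le C$.
\item[(ii)] If the kernels in \eqref{surf} and \eqref{gA} are smoothly cut off at distance $\rho\ge1$, then $h$ (in $C^{0,\beta-\alpha}$), $g_A$ and their derivatives in $\xi$ change by at most $C\rho^{-\alpha}$. Formula \eqref{cons} also holds for the derivatives in $\xi$.
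\item[(iii)] For fixed $\rho$, the truncated versions of $h$ and $Dh[\xi]$ near a point, and $T_j$ and $DT_j[\xi]$, depend only on the parametrization and on $\xi$, modulo constants, within distance $C\rho$. This dependence is locally Lipschitz in $C^{1,\beta}$.
\end{itemize}
\end{proposition}

We refer to (ii) and (iii) as \emph{locality}. For instance, they give $T_j\to b$ and $DT_j[\xi]\to\dot b$ along an end.

A system with $H\equiv H_0$ is \emph{regular} if $L$ has a bounded right inverse. We will also impose finitely many linear conditions on the numbers $\dot a$ of the ends. The system is \emph{regular with these conditions} if $L$, augmented by the corresponding functionals, has a bounded right inverse. Equivalently, it is regular and these functionals take arbitrary values on $\ker L$.

\begin{lemma}\label{ift}
Let $\Sigma$ satisfy {\rm(G1)--(G3)}, and assume that the augmented operator $L$ has a right inverse of norm at most $M$. If $\|\cF(0)\|$ is small, depending on $M$, then there is a field $\xi=O(\|\cF(0)\|)$ satisfying the conditions such that $Y_\xi(\Sigma)$ has NMC $H_0$ and is regular with these conditions.

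If everything is invariant under a finite group of isometries, then $\xi$ can be taken invariant. For the existence of $\xi$ it then suffices to have a right inverse between the invariant subspaces.
\end{lemma}

\begin{proof}
The contraction principle gives a small zero $(\xi,\lambda)$ of the augmented map. Substituting $h(\xi)=\sum\eta_Z\lambda_Z\cdot\nu$ in $g_Z(\xi)=0$ gives a homogeneous linear equation for $\lambda_Z$, whose matrix is close to the one in \eqref{gram}. Hence $\lambda=0$ and $h(\xi)=0$.

The augmented derivative at $(\xi,0)$ still has a right inverse. Up to the identification given by $Y_\xi$, it differs from the operator of the new system only in the normal that multiplies $\lambda_Z$, which is a small perturbation. In the invariant case we average the right inverse over the group.
\end{proof}

\section{The linearized operator at a Delaunay hypersurface}\label{s:lin}

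\begin{proposition}\label{delaunay}
For all sufficiently small $a>0$, the system $D_a$ is regular, $\tau(a)\ne0$ and $\tau'(a)\neq0$.
\end{proposition}

On a smooth CNMC hypersurface we have $Dh[\xi]=\cJ(\xi\cdot\nu)$, where
$$
\cJ\phi(x)=2\,PV\int\bigl\{\phi(x)\,\nu(x)\cdot\nu(y)-\phi(y)\bigr\}K(x-y)\,dy
$$
is the Jacobi operator; see \cite{DPW} and \cite[Section 6]{FFMMM}. Translation invariance gives $\cJ\nu_i=0$. The operator $\cJ$ is an elliptic pseudodifferential operator of order $1+\alpha$. Interior regularity in H\"older spaces \cite[Chapter 13, \S8]{T} therefore gives
\begin{equation}\label{schauder}
\|\phi\|_{C^{1,\beta}(\{|t|\le2\})}\le C\Bigl(\|\cJ\phi\|_{C^{0,\beta-\alpha}(\{|t|\le3\})}+\sup\frac{|\phi|}{(1+|t|)^{3/2}}\Bigr)
\end{equation}
on the cylinder $D_0$.

By \cite[Proposition 2.3]{CFW}, the difference quotients of the profile of $D_a$ solve a linear equation whose operator is within $O(a)$ of that of the cylinder. Applying \eqref{schauder} to them and iterating, we get $\|U_a-\mu\|_{C^k}\le C_ka$ for all $k$. Thus \eqref{schauder} holds on $D_a$, uniformly for small $a$. By interpolation, the functions
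$$
\psi_1=\nu_1/a,\qquad\psi_i=\nu_i\quad(2\le i\le N)
$$
converge smoothly as $a\to0$ to $\sin x_1$ and to the components $\theta_i$ of $\theta$. We denote their span by $\cN_a$, and the span of their limits by $\cN_0$.

For $\phi$ of at most linear growth and $\psi$ periodic, define the Wronskian
$$
W_j(\phi,\psi)=2\iint_{t(x)<j<t(y)}\bigl\{\phi(x)\psi(y)-\psi(x)\phi(y)\bigr\}K(x-y).
$$
It converges because $\alpha<1$ and $N+\alpha>3$. By antisymmetry,
\begin{equation}\label{green}
W_k(\phi,\psi)-W_j(\phi,\psi)=\int_{\{j\le t\le k\}}(\psi\cJ\phi-\phi\cJ\psi).
\end{equation}
Moreover,
\begin{equation}\label{DT}
DT_j[\xi]=W_j(\xi\cdot\nu,\nu).
\end{equation}
Indeed, for compactly supported $\xi$ both sides have the same increments and tend to zero as $j\to-\infty$. The general case follows by cutting off $\xi$ at a large scale and using locality.

\begin{lemma}\label{liouville}
On $D_0$, let $\phi$ have at most linear growth, with $\cJ\phi=0$ and $W_0(\phi,\psi)=0$ for all $\psi\in\cN_0$. Then $\phi\in\cN_0$.
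\end{lemma}

\begin{proof}
Write $s=x_1$. On spherical harmonics of degree $k$, the operator $\cJ$ is the Fourier multiplier in $s$ with symbol
$$
m_k(\kappa)=2\int_\R\{K_1(s)-K_k(s)\cos\kappa s\}\,ds,
$$
where
$$
K_k(s)=\mu^{N-2}\int_{S^{N-2}}\frac{P_k(\sigma_1)\,d\sigma}{(s^2+2\mu^2(1-\sigma_1))^{(N+\alpha)/2}}
$$
and $P_k$ is the zonal polynomial with $P_k(1)=1$.

The kernel here is a positive superposition of exponentials $e^{r\sigma_1}$, $r>0$. The integral of $e^{r\sigma_1}P_k(\sigma_1)$ is a positive multiple, independent of $k$, of the Bessel function $I_{k+(N-3)/2}(r)$, which is positive and strictly decreasing in $k$. Hence $K_1>K_k>0$ and $m_k>0$ for $k\ge2$, and $m_1$ vanishes only at $0$. By \cite[Lemma 2.5 and Proposition 3.2]{CFW}, $m_0$ vanishes only at $\pm1$, and $m_0'(1)>0$.

Each $m_k$ is $C^2$, because $\int s^2K_k<\infty$. So if $\zeta\in C_c^\infty(\{m_k\ne0\})$, the inverse Fourier transform of $\zeta/m_k$ is integrable with weight $1+|s|$, and it can be used as a test function. It follows that each component of $\phi$ of degree $k$ has Fourier transform supported in $\{m_k=0\}$. Using the growth bound and $m_0'(1)\ne0$, we obtain
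$$
\phi=c_1\cos s+\sum_{i\ge2}c_i\,s\theta_i\quad\text{modulo }\cN_0 .
$$
Now $W_0(\cos s,\sin s)$ is a nonzero multiple of $\int s\sin s\,K_0=m_0'(1)/2$, and $W_0(s\theta_i,\theta_i)$ is a nonzero multiple of $\int s^2K_1$. All other pairings of these functions with the basis of $\cN_0$ vanish. Thus all $c_i$ are zero.
\end{proof}

Let $[\phi]_j$ be the distance from $\phi$ to $\cN_a$ in $C^{1,\beta}(\{|t-j|\le2\})$, and let $[\phi]=\sup_j[\phi]_j$.

\begin{lemma}\label{apriori}
For small $a>0$, every $\phi$ on $D_a$ with $[\phi]<\infty$ satisfies
$$
[\phi]\le C\Bigl(\|\cJ\phi\|_{C^{0,\beta-\alpha}}+\sup_{i,j}|W_j(\phi,\psi_i)|\Bigr).
$$
If $\cJ\phi$ and $W_j(\phi,\nu)$ vanish for large $|t|$ and $|j|$, then $[\phi]_j\to0$ as $|j|\to\infty$.
\end{lemma}

\begin{proof}
If the estimate fails, there are $a_n\to0$ and $\phi_n$ with $[\phi_n]=1$ and $[\phi_n]_0\ge1/2$ for which the right side tends to zero. The best approximations from $\cN_{a_n}$ at $j$ and at $j+1$ differ by a bounded amount. After subtracting the one at $j=0$, the local $C^{1,\beta}$ norms of $\phi_n$ are therefore at most $C(1+|t|)$.

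A subsequence converges locally to a function satisfying the hypotheses of Lemma~\ref{liouville}, hence to an element of $\cN_0$. Subtracting the corresponding element of $\cN_{a_n}$, we get $\phi_n/(1+|t|)^{3/2}\to0$ uniformly. Then \eqref{schauder} gives $[\phi_n]_0\to0$, a contradiction.

For the last assertion, apply the same argument to translates of $\phi$, with $a$ fixed. Their limits belong to $\cN_a$ by the estimate just proved.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{delaunay}]
\emph{Step 1: Jacobi fields.} A solution of $\cJ\phi=0$ with $[\phi]<\infty$ has constant Wronskian $W(\phi,\nu)\in\R^N$, and this vector determines $\phi$ modulo $\cN_a$.

The fields \eqref{geom} give $N$ such solutions $\dot D\cdot\nu$ which are independent modulo $\cN_a$. Indeed, those obtained by tilting the axis are unbounded, and $\partial_aD_a\cdot\nu$ is rotationally symmetric, even in $t$, and nonzero at $t=0$. By \eqref{DT}, the map $(\dot a,\dot u)\mapsto\dot b$ is therefore invertible. This means that $\tau(a)\tau'(a)\ne0$.

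It also follows that these solutions and $\cN_a$ account for all Jacobi fields with $[\phi]<\infty$. Under $t\mapsto t+1$ the function $\dot D\cdot\nu$ increases by $\dot P\cdot\nu$. Hence all periodic Jacobi fields of integer period belong to one finite-dimensional space $\mathcal K$ of $1$-periodic functions.

\emph{Step 2: data with zero total force.} Let $(f,g)\in\cY$ have compact support, with $\sum g_Z=0$. By \eqref{gram} there is a unique $\lambda$ such that $\tilde f=f+\sum\eta_Z\lambda_Z\cdot\nu$ satisfies $\int_Z\tilde f\nu=g_Z$ for all $Z$. Put $G_j=\sum_{Z\subset\{t\le j\}}g_Z$. We claim that
\begin{equation}\label{solve}
\cJ\phi=\tilde f,\qquad W_j(\phi,\nu)=G_j
\end{equation}
has a solution with $[\phi]<\infty$.

Extend $\tilde f$ with a large period $n$ and subtract its $L^2$ projection on $\mathcal K$. This projection is $O(1/n)$, and it is orthogonal to $\nu$ on each cell. The Fredholm alternative on the compact quotient gives an $n$-periodic solution. By \eqref{green}, its Wronskian is the periodic extension of $G_j$ plus a constant, and we remove the constant by adding a Jacobi field. Lemma~\ref{apriori} now allows us to let $n\to\infty$ modulo $\cN_a$, which proves the claim.

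The solution of \eqref{solve} is unique modulo $\cN_a$, so it depends linearly on the data. It satisfies $[\phi]\le C\|(f,g)\|$ and $[\phi]_j\to0$. Let $q_j\cdot\nu$ be the $L^2$ projection of $\phi$ on $\cN_a$ in the $j$-th cell, and let $q(t)$ interpolate the $q_j$ by a partition of unity. Then
$$
\xi=q+(\phi-q\cdot\nu)\nu
$$
satisfies $\xi\cdot\nu=\phi$, $\|\xi\|\le C[\phi]$ and $\nabla\xi\to0$. Thus $\xi\in\cX$ and $L(\xi,\lambda)=(f,g)$.

\emph{Step 3: general data.} By density, Step 2 gives a right inverse on the subspace $\sum g_Z=0$. For $\xi=\chi(t)\dot D$ we have $\sum Dg_Z[\xi]=\dot b$, which is arbitrary by Step 1. This completes the right inverse.
\end{proof}

\section{Nonlinear problems to be solved: crossings and gluing}\label{s:glue}

\subsection{Two tubes which bend each other}

\begin{proposition}\label{cross}
Let $D_a$ and $D_{a'}$ have deviation less than $\delta_0$. For every sufficiently small $\omega>0$ there is a regular system, called a \emph{crossing}, consisting of a main tube and an auxiliary tube with the following properties.
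\begin{itemize}
\item[(i)] The main ends have amplitude $a$ and directions $\pm\cos\omega\,e_1+\sin\omega\,e_3$. The auxiliary ends have amplitude $a'$ and directions $\pm\cos\omega'e_2-\sin\omega'e_3$, where $\tau(a')\sin\omega'=\tau(a)\sin\omega$.
\item[(ii)] On $\ker L$ one can prescribe independently the two variations $\dot u$ at the main ends, a common value of $\dot a$ at the main ends, and a common value of $\dot a$ at the auxiliary ends.
\item[(iii)] The two tubes are deformations of copies of $D_a$ and $D_{a'}$ by fields whose norms tend to zero with $\omega$.
\end{itemize}
\end{proposition}

\begin{proof}
Place $D_a$ along $\R e_1$ and $D_{a'}$ along $de_3+\R e_2$, with $t=0$ at the closest points of the axes. For large $d$ their union satisfies (G1)--(G3) uniformly. It is invariant under the reflections $x_i\mapsto-x_i$, $i\ne3$, and locality gives $\cF(0)=O(d^{-\alpha})$.

We impose that the two numbers $\dot a$ of each tube have sum zero. A single Delaunay tube is regular with this condition, because $\partial_aD_a$ is in the kernel. Apply its right inverse on each tube separately, normalizing the fields to have mean zero on the sections $t=0$. The result is bounded in $\cX$, uniformly in $d$, and by locality it is a right inverse up to $O(d^{-\alpha})$.

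A Neumann series and Lemma~\ref{ift} now give a symmetric solution $\Sigma_1\cup\Sigma_2=\partial E_1\cup\partial E_2$, regular with these conditions. The deformation is $O(d^{-\alpha})$ and depends continuously on $d$. By symmetry, the ends have the amplitudes and directions in (i), for some angles $\omega(d)$ and $\omega'(d)$ which tend to zero.

Let $A$ exhaust $\Sigma_1$ in \eqref{gA}. For the solution and for all its small deformations we obtain
\begin{equation}\label{balance}
\sum_{Z\subset\Sigma_1}g_Z=b_++b_-+F,\qquad F=\iint_{\Sigma_1\times\Sigma_2}\Phi,
\end{equation}
where $b_\pm$ are the forces of the ends of $\Sigma_1$. The proof of Lemma~\ref{flux} shows that $\int_{\Sigma_2}\Phi(x,y)\,dy=-2\nu(x)\int_{E_2}K(x-y)\,dy$. Hence
\begin{equation}\label{F}
F=-2\iint_{E_1\times E_2}\nabla K(x-y)\,dx\,dy .
\end{equation}
Rescaling by $d$ and using dominated convergence, we find
$$
F=(c+o(1))\,d^{1-N-\alpha}e_3,
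$$
where $c$ is a nonzero multiple of $\iint_{\R^2}(1+s^2+s'^2)^{-(N+\alpha+2)/2}\,ds\,ds'$. Formula \eqref{balance} and its analogue for $\Sigma_2$ give
$$
2\tau(a)\sin\omega=-F\cdot e_3=2\tau(a')\sin\omega' .
$$
Thus $\omega(d)\ne0$. After a reflection, $\omega(d)$ takes all small positive values by continuity.

It remains to prove (ii). Since the solution is regular with the conditions above, there are symmetric kernel elements with arbitrary variations of the two amplitudes. Rotations also belong to the kernel. So we need only one more symmetric kernel element, which fixes the amplitudes and changes $\omega$.

Let $\xi_0=0$ on $\Sigma_1$ and $\xi_0=de_3$ on $\Sigma_2$. Then $\|\xi_0\|\le C$, and $L\xi_0=O(d^{-\alpha})$ by locality. Hence there is a symmetric $\xi_1=O(d^{-\alpha})$ such that $\xi_0+\xi_1$ is in the kernel and fixes the amplitudes. Differentiating \eqref{F} and rescaling as before,
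$$
DF[\xi_0]=\bigl((1-N-\alpha)c+o(1)\bigr)d^{1-N-\alpha}e_3 .
$$
Extending $\xi_1$ to a Lipschitz field on $\R^N$ and changing variables in \eqref{F}, we get $|DF[\xi_1]|\le C\|\xi_1\|d^{1-N-\alpha}$. So $DF[\xi_0+\xi_1]\ne0$, and the derivative of \eqref{balance} gives $\dot\omega\ne0$.
\end{proof}

\subsection{End-to-end gluing}
A \emph{net} consists of finitely many distinct points $x_v\in\R^N$, a regular system $S_v$ for each $v$, and a pairing of some of their ends. A pair $e$ consists of an end of $S_v$ and an end of $S_w$, $v\ne w$, with the same amplitude $a_e$ and with directions $u_e$ and $-u_e$, where $u_e=(x_w-x_v)/|x_w-x_v|$. It is represented by the \emph{edge} $[x_v,x_w]$. An unpaired end of $S_v$ with direction $u$ is represented by the \emph{ray} $x_v+[0,\infty)u$.

The net is \emph{embedded} if its edges and rays meet only at common endpoints and the rays have distinct directions. We also allow \emph{ties}. A tie consists of two unpaired ends of equal amplitude, with the condition that their numbers $\dot a$ agree.

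Given $k_v\in\ker L_{S_v}$ and $y_v\in\R^N$ for each $v$, let $\Lambda(k,y)$ be the collection of the vectors
\begin{equation}\label{Lambda}
\dot b_{v,e}+\dot b_{w,e},\qquad y_w-y_v+\frac{|x_w-x_v|}{2\ell(a_e)}\bigl(\dot P_{w,e}-\dot P_{v,e}\bigr)
\end{equation}
for all edges, together with the differences of $\dot a$ for all ties. We call the two vectors in \eqref{Lambda} the mismatches of force and of position.

For large $R$ we define an approximate solution $\Sigma_R$. Translate $S_v$ by $Rx_v$. For an edge $e$, let $n$ be the integer nearest to $R|x_w-x_v|/\ell(a_e)$. Let $X_v$ and $X_w$ parametrize the two ends. In $X_w$ replace $t$ by $n-t$ and change $\theta$ by an orthogonal map, so that $\nabla X_v$ and $\nabla X_w$ approach the same $Q\nabla D_{a_e}$. This is possible because $U_{a_e}$ is even. Replace the two ends by
\begin{equation}\label{XR}
X=(1-\chi_n)X_v+\chi_nX_w .
\end{equation}
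Here $\chi_n(t)=\chi_*(t/n)$ increases smoothly from $0$ to $1$ in $[n/3,2n/3]$, and $\chi_*(s)+\chi_*(1-s)=1$.

\begin{theorem}\label{glue}
Suppose that the net is embedded and that $\Lambda$ is onto. Then for large $R$ there is a field $\xi$ on $\Sigma_R$, with $\|\xi\|\to0$ as $R\to\infty$, such that $Y_\xi(\Sigma_R)$ has NMC $H_0$, has equal amplitudes at tied ends, and is regular with the ties.

If the net is invariant under a finite group of isometries acting freely on the vertices, and $\Lambda$ is onto between the invariant subspaces, the same holds except possibly for regularity.
\end{theorem}

\begin{proof}
Throughout, $o(1)$ refers to $R\to\infty$.

\emph{Step 1: the error.} For $n/5\le t\le4n/5$ we have $X_w-X_v=o(R)$, and both gradients equal $Q\nabla D_{a_e}+o(1)$. So the same is true of $\nabla X$. A Delaunay end stays within $o(t)+O(1)$ of its ray, and the net is embedded. Therefore $\Sigma_R$ is a system satisfying (G1)--(G3) with $M$ independent of $R$. Its deviation exceeds the largest deviation of the $S_v$ by at most $o(1)$.

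Call $\{n/4\le t\le3n/4\}$ the \emph{middle} of an edge, and call the remaining part of $\Sigma_R$ which comes from $S_v$ the \emph{star} of $v$. Within distance $cR$ of this star, $\Sigma_R$ coincides with $S_v$. By locality, $h=o(1)$ on the star, and $g_A=o(1)$ for its segments.

On a middle, all sections are $\sqrt R$-isolated. Comparison with $QD_{a_e}$ gives $h=o(1)$ and $T_j=\tau(a_e)u_e+o(1)$, and so $g_A=o(1)$ by \eqref{cons}. Every segment of $\Sigma_R$ is a union of a bounded number of segments of these two kinds. Hence $\cF(0)=o(1)$.

\emph{Step 2: solving on the pieces.} Let $(f,g)\in\cY$ and values for the ties be given, with norm at most one. Transfer $(f,g)$ to $S_v$ by the parametrizations, cutting it off at $t=4n/5$ on the paired ends, where $t$ is measured from $v$. The result has bounded norm. Let $(\xi_v,\lambda_v)$ be given by the right inverse on $S_v$, with $\xi_v$ vanishing at a fixed point of $S_v$.

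On an edge from $v$ to $w$ we use the common parameter of \eqref{XR}. Put $\zeta=\xi_w-\xi_v$, and let $\bar\zeta(t)$ be its mean over $\theta$. On the middle, $\xi_v$ and $\xi_w$ have the same data $g$. By \eqref{cons}, the vector $DT_j[\xi_v]-DT_j[\xi_w]$ is therefore independent of $j$ there, up to $o(1)$. Let $m_e$ be its average over the middle, and put
$$
m_e'=\frac1R\int\chi_n'(t)\bar\zeta(t)\,dt .
$$
Both $m_e$ and $m'_e$ are bounded.

Now add $k_v+Ry_v$ to $\xi_v$. Along an end of $S_v$, the mean of $k_v$ is $t\dot P+o(t)$, and $DT_j[k_v]\to\dot b$. Consequently $(m_e,m_e')$ changes by the vectors \eqref{Lambda}, up to $o(1)$. Restrict $(k,y)$ to a finite-dimensional subspace on which $\Lambda$ is bijective. For large $R$ we can then make a bounded correction, linear in the data, after which $m_e=m_e'=0$ on all edges and the ties have the given values.

\emph{Step 3: patching.} On the star of $v$ set $(\xi,\lambda)=(\xi_v,\lambda_v)$. On a middle set
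$$
\xi=\xi_v+\chi_n\zeta-\int_0^t\chi_n'\bar\zeta,\qquad \lambda=(1-\chi_n)\lambda_v+\chi_n\lambda_w .
$$
These definitions agree, because $m_e'=0$. Since $\zeta-\bar\zeta$ is bounded in $C^{1,\beta}$,
\begin{equation}\label{grad}
\nabla\xi=(1-\chi_n)\nabla\xi_v+\chi_n\nabla\xi_w+O(1/R)\quad\text{in }C^{0,\beta}.
\end{equation}

We check that $\|\xi\|\le C$. The Lipschitz bound holds within a star by construction. By \eqref{grad} it holds for a point in a middle and a point within distance $cR$ of it. Every other pair satisfies $|x-y|\ge c(R+|x|+|y|)$, and there we use $|\xi(x)|\le C(R+|x|)$.

On the stars, locality gives $L(\xi,\lambda)=(f,g)+o(1)$. On a middle, $\chi_n$ is constant up to $o(1)$ on every set of fixed size. Thus \eqref{grad} and locality give
\begin{align*}
Dh[\xi]-\sum\eta_Z\lambda_Z\cdot\nu&=f+o(1),\\
DT_j[\xi]&=(1-\chi_n)DT_j[\xi_v]+\chi_nDT_j[\xi_w]+o(1).
\end{align*}
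Since $m_e=0$, the last expression equals $DT_j[\xi_v]+o(1)$. By \eqref{cons}, $Dg_A[\xi]=\sum_{Z\subset A}g_Z+o(1)$ for every segment $A$ of the middle.

All these errors are uniform in the data. We have thus constructed a bounded linear right inverse up to an error of norm $o(1)$. A Neumann series and Lemma~\ref{ift} finish the proof. In the invariant case we make all choices equivariantly and use only invariant data.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

A \emph{queue} is a system $S$ with NMC $H_0$ consisting of oriented noncompact tubes $\Sigma_1,\dots,\Sigma_p$, $p\ge2$, with the following properties. The directions of its ends are pairwise nonparallel. For each $i<p$, the terminal end of $\Sigma_i$ is tied to the initial end of $\Sigma_{i+1}$. Finally, $S$ is regular with these ties. A crossing with $a=a'=a_0$ is a queue.

We describe how to join $\Sigma_1$ to $\Sigma_2$. Let $u^+$ and $u^-$ be the directions of the first two tied ends, and let $a$ be their amplitude. Let $a'$ be the amplitude of the terminal end of $\Sigma_p$. Consider a closed polygon $x_0,x_1,\dots,x_m,x_{m+1}=x_0$, $m\ge10$, with
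$$
x_0=0,\qquad x_1\in(0,\infty)u^+,\qquad x_m\in(0,\infty)u^-,
$$
whose exterior angles at $x_1,\dots,x_m$ are small and nonzero.

Put $S$ at $x_0$. At each other vertex put a rotated crossing with amplitudes $a$ and $a'$ whose main ends point along the two edges. Pair the ends along the polygon. Orient the auxiliary tubes and append them to the list after $\Sigma_p$, tying each one to its predecessor. Keep the old ties other than the first. This defines a net.

\begin{lemma}\label{generic}
Given a smooth immersed path $\gamma$ and $\delta>0$, the polygon can be chosen so that its exterior angles at $x_1,\dots,x_m$ are less than $\delta$, a part of it is uniformly $\delta$-close to $\gamma$ in a suitable parametrization, the net is embedded, and its rays are pairwise nonparallel.
\end{lemma}

\begin{proof}
Extend $\gamma$ to a smooth immersed path which starts at $0$ along the ray of $u^+$ and returns to $0$ along the ray of $u^-$. Inscribe a fine polygon in it. Perturb the free vertices $x_2,\dots,x_{m-1}$ so that the vertices are distinct, the angles are nonzero, and no free vertex lies on an edge or ray issuing from $0$. The remaining requirements are finitely many open conditions, so it suffices to achieve each of them by an arbitrarily small perturbation.

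Call the edges and rays \emph{members}. Those issuing from $0$ stay fixed. Any other edge depends on two consecutive vertices, and any other ray on three. (If $N>3$, a ray also depends on the choice of $e_2$ in the crossing, which we carry along continuously.)

Suppose that the last of these vertices, $x_j$, is free. We \emph{move} the member by rotating $x_j$ about the line through $x_{j-2}$ and $x_{j-1}$. By Proposition~\ref{cross}(i), the member is neither parallel nor perpendicular to this line. So its own line sweeps a nonflat circular cone with apex $x_{j-1}$. For all but finitely many angles, it misses a given point other than the apex, misses a given segment or ray not containing the apex, and is not parallel to a given vector. There is an analogous move when the first vertex is free, and every member which is not fixed has at least one move.

We first use these moves to ensure that no member contains a vertex other than its endpoints. Next, take two members without a common endpoint. One of them has a move which does not affect the other. This is clear if one is fixed. Otherwise, use the last vertex of the later member or the first vertex of the earlier one. If neither of these is free, the two members are at opposite ends of the polygon and any move will do. The move makes the members disjoint and nonparallel. Finally, members with a common endpoint have nonparallel directions by construction.
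\end{proof}

\begin{lemma}\label{onto}
For this net, $\Lambda$ is onto.
\end{lemma}

\begin{proof}
The mismatch of force on an edge is
$$
\tau'(a)(\dot a_{v,e}-\dot a_{w,e})\,u_e+\tau(a)(\dot u_{v,e}+\dot u_{w,e}),
$$
and $\tau(a)\tau'(a)\ne0$. At the crossings we use only the kernel elements of Proposition~\ref{cross}(ii). The sum of the numbers $\dot a_{v,e}-\dot a_{w,e}$ around the polygon then equals the value of the first tie of $S$.

Since $S$ is regular with its ties, we can choose $k_0$ so that this sum and the other old ties have the required values. Next choose the values $\dot a$ of the main tubes one after another, to obtain the required components along all the $u_e$. Choose those of the auxiliary tubes one after another, to obtain the required values of the new ties.

Each edge has at least one endpoint at a crossing, so the components orthogonal to $u_e$ can be prescribed through the $\dot u$. On an edge between two crossings we may still add any vector $\upsilon\perp u_e$ to $\dot u_{v,e}$ and subtract it from $\dot u_{w,e}$. This changes only the mismatch of position, by $-|x_w-x_v|\upsilon$. Using two nonparallel edges, we can prescribe the sum of the mismatches of position around the polygon. The individual mismatches are then prescribed by the $y_v$.
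\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (completed)]
Let $(\gamma_k)$ be a sequence of smooth immersed paths which is dense in $C([0,1];\R^N)$. Fix $\eps'<\delta_0$ so small that deviation at most $\eps'$ implies (ii). Let $S_1$ be a crossing with $a=a'=a_0$ and deviation less than $\eps'$, translated so that its first tube contains $0$.

Suppose that $S_k$ is a queue of deviation less than $\eps'$. Apply Lemma~\ref{generic} to $\gamma_k$, with $\delta\le1/k$ so small that the new crossings have deviation less than $\eps'$. By Lemma~\ref{onto} and Theorem~\ref{glue}, for every large $R_k$ we obtain a queue $S_{k+1}=Y_k(\Sigma_{R_k})$ of deviation less than $\eps'$. We normalize $Y_k(0)=0$.

There are $\kappa_k,M_{k+1}>0$, independent of $R_k$, such that with $r_k=\kappa_kR_k$,
$$
\Sigma_{R_k}\cap B_{2r_k}=S_k\cap B_{2r_k},\qquad |S_{k+1}\cap B_r|\le M_{k+1}r\quad\text{for }r\ge1 .
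$$
We choose $R_k\ge k$ so large that:
\begin{itemize}
\item[(a)] $r_k\ge2r_{k-1}$, and $\Theta\ge2^NM_{k+1}$ on $[r_k/2,\infty)$;
\item[(b)] $\|Y_k-\mathrm{id}\|\le2^{-k-3}$;
\item[(c)] for each $i\le k$, a segment of the first tube of $S_{k+1}$, scaled by $1/R_i$, follows $\gamma_i$ as in (iii) with error less than $2/i$.
\end{itemize}
Property (c) holds for $i=k$ because the rescaled tube converges to the polygon as $R_k\to\infty$. It persists for $i<k$ because $Y_k$ tends to the identity on compact sets.

Let $\Omega_k=S_k\cap B_{r_k}$, so that $Y_k(\Omega_k)\subset\Omega_{k+1}$. By (b), the maps $Y_j\circ\dots\circ Y_k$ converge in $C^{1,\beta}(\Omega_k)$ as $j\to\infty$ to a map $\Psi_k$ with bi-Lipschitz constant less than $2$. Put $\Sigma=\bigcup_k\Psi_k(\Omega_k)$. For $j\ge k$, every point of $S_j\cap B_{r_k/2}$ comes from a point of $\Omega_k$. Hence
\begin{equation}\label{local}
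\Sigma\cap B_{r_k/2}\subset\Psi_k(\Omega_k).
\end{equation}
So $\Sigma$ is a properly embedded hypersurface, and $S_j\to\Sigma$ locally in $C^{1,\beta}$. The sets bounded by $S_j$ converge locally to an open set $E$ with boundary $\Sigma$. The contribution of $\{|x-y|>\rho\}$ to \eqref{vol} is $O(\rho^{-\alpha})$ for any set. We may therefore pass to the limit in \eqref{vol}, and this gives (i).

Let $X_k$ parametrize the first tube of $S_k$, so that $X_{k+1}=Y_k\circ X_k$ for $t\le t_k$, where $t_k\to\infty$. These maps converge locally to an embedding $X$ into $\Sigma$ of deviation at most $\eps'$. This gives (ii).

At each step the second tube is joined to the first, and all later tubes advance by one place in the queue. Hence, after finitely many steps, the image of $\Omega_k$ lies in a compact segment of the first tube, and its parameters do not change afterwards. By \eqref{local}, $X$ is proper and its image is all of $\Sigma$. In particular, $E$ is a single solid tube.

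Property (iii) follows from (c) and the density of $(\gamma_k)$. Finally, if $r_{k-1}\le2r\le r_k$, then \eqref{local} and (a) give
$$
|\Sigma\cap B_r|\le2^{N-1}|S_k\cap B_{2r}|\le2^NM_kr\le r\,\Theta(r),
$$
which is (iv).
\end{proof}

\section{Regularity of the NMC operator}\label{s:reg}

\begin{proof}[Proof of Proposition~\ref{smooth}]
Consider $Y=\mathrm{id}+\xi$, where $\xi$ is complex-valued and small in the norm \eqref{norm}, with no condition at infinity. We extend the scalar product bilinearly. Let $n_Y$ be the normal of $Y$ multiplied by its area factor. It is a polynomial in $\nabla\xi$, and it is orthogonal to the image of $\nabla Y$.

Put $d=|x-y|$ and $z=Y(x)-Y(y)$. Then $z\cdot z=d^2(1+O(\|\xi\|))$, so its powers are holomorphic in $\xi$. Pulled back to $\Sigma$, the integrand of \eqref{surf} is a multiple of
$$
k(x,y)=\bigl(z\cdot n_Y(y)\bigr)(z\cdot z)^{-(N+\alpha)/2}.
$$
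The orthogonality and (G1) give
\begin{equation}\label{kernel}
|k(x,y)|+d\,|\nabla_xk(x,y)|\le C\min\{d^\beta,1\}\,d^{1-N-\alpha}.
\end{equation}
By (G1) and (G2), $\int k(x,y)\,dy$ is bounded. If $|x-x'|=\delta$ is small, we split the integral at $d=C\delta$ and find
\begin{align*}
\int|k(x,y)-k(x',y)|\,dy&\le C\int_0^{C\delta}s^{\beta-\alpha-1}ds+C\delta\int_\delta^1s^{\beta-\alpha-2}ds+C\delta\\
&\le C\delta^{\beta-\alpha}.
\end{align*}
So $h$ is bounded in $C^{0,\beta-\alpha}$. By \eqref{kernel} and (G2), the part $d\ge\rho$ contributes at most $C\rho^{2-N-\alpha}$ to this norm.

The pullback of $\Phi$ is holomorphic in $\xi$ and bounded by $Cd^{1-N-\alpha}$. The set of pairs in $A\times(\Sigma\setminus A)$ with $d\le s$ has measure at most $Cs^N$ for $s\le1$, and at most $Ms^2$ for $s\ge1$. Summing over dyadic scales, we see that the double integral in \eqref{gA} is bounded uniformly in $A$. The pairs with $d\ge\rho$ contribute at most
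$$
C\rho^{3-N-\alpha}\le C\rho^{-\alpha}.
$$
The term $\int_An_Y$ is a difference of two vector areas, each of which is a bounded polynomial in $\nabla\xi$ on one section. The same estimates apply to $T_j$.

All these quantities are thus bounded holomorphic functions of $\xi$, and Cauchy's estimates bound their derivatives. This proves (ii). Part (iii) follows by applying the same estimates to the truncated integrals, since a nearby parametrization is locally a small deformation of the given one.

By (G3) and the smoothness of $a\mapsto(\ell(a),U_a)$, the map $\xi\mapsto Y_\xi-\mathrm{id}$ is smooth in the norm \eqref{norm}, with uniform bounds. This gives the estimates in (i). Finally, $Y_\xi(\Sigma)$ has Delaunay ends. By (ii) and (iii), $h\to0$ and $T_j$ converges along each of them. In view of \eqref{cons}, $\cF$ takes its values in $\cY$.
\end{proof}

\section{Knotted tori with constant nonlocal mean curvature}\label{s:knots}

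\begin{proof}[Proof of Theorem~\ref{knots}]
Let $\iota$ be the rotation of angle $\pi$ which reverses the knot. Inscribe in the knot a fine polygon of the same knot type, with vertices
$$
x_1,\dots,x_m,\ \iota x_m,\dots,\iota x_1,\qquad m\ge10,
$$
and with small exterior angles. After a perturbation, these angles are nonzero. At each vertex put a crossing with $a=a'=a_0$, in an $\iota$-invariant way, and pair the main ends along the polygon. There are no ties.

\emph{Step 1: the net is embedded for generic $x_1,\dots,x_m$.} The symmetric polygons with no three consecutive vertices collinear form a connected open subset of $\R^{3m}$. Since $\omega'=\omega$, the lines of the members are defined and real analytic on all of this set. It is therefore enough to show that any two members without a common endpoint lie on skew lines for one such polygon.

Start from the regular $2m$-gon, in which the line of a member contains no vertex other than its endpoints. We use the moves of Lemma~\ref{generic}, performed symmetrically. Only the two edges which cross the axis of $\iota$ have no move, and these become skew to each other when $x_m$ is turned about that axis. For any other pair depending on disjoint sets of the $x_i$, we move one member.

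In the remaining case we may assume, after reversing the numbering, that neither member depends on $x_m$. Let $j\ge j'$ be the largest indices on which they depend. If $j>j'$, we use the move of $x_j$. If $j=j'$, one member issues from $x_{j-1}$ and the other from $\iota x_{j-1}$. Rotate $x_1,\dots,x_m$ slightly about the line through these two points. The two members then turn about this line in opposite senses, and so they become skew.

\emph{Step 2: $\Lambda$ is onto between the invariant subspaces.} Orient the polygon, and let $m_e$ denote prescribed mismatches of force. The proof of Lemma~\ref{onto} shows that the image of $\Lambda$ contains all data with
$$
\sum_em_e\cdot u_e=0 .
$$
For invariant data we have $m_{\iota e}=\iota m_e$, whereas $u_{\iota e}=-\iota u_e$ because $\iota$ reverses the polygon. Thus the sum vanishes. Averaging a preimage over $\{\mathrm{id},\iota\}$ gives an invariant preimage.

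Theorem~\ref{glue} now yields a system with NMC $H_0$, consisting of one closed tube and $2m$ tubes with Delaunay ends. By Proposition~\ref{cross}(iii), the main tube of each crossing is a small Lipschitz deformation of a straight tube. The final correction is also small in the Lipschitz norm, so it extends to an isotopy of $\R^3$. Hence the closed tube has the knot type of the polygon.
\end{proof}

\end{document}
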